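# No computable dimension reduction in Schatten classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1\le p<\infty$ and $p\ne2$. We show that the size of the matrices needed to embed a $k$-dimensional subspace of the Schatten class $S_p$ with constant distortion grows faster than every computable function of $k$. The same holds for $n$-point subsets. For $p=1$ this answers questions of Naor, Pisier and Schechtman and of Regev and Vidick. We also obtain a tracial von Neumann algebra whose $L_p$-space is not finitely representable in $S_p$ with any constant. The proofs convert an embedding into an approximate group representation, analyze its matrix-valued Fourier coefficients in the spirit of Moore and Russell, and apply $\mathrm{MIP}^*=\mathrm{RE}$.

## 1. Introduction

Let $S_p$ be the space of operators on $\ell_2$ with finite norm $\|A\|_p=(\operatorname{Tr}|A|^p)^{1/p}$. Let $S_p^m$ be the space $M_m$ of complex $m\times m$ matrices with this norm. A map has *distortion at most $D$* if, after rescaling, it multiplies every distance by a factor in $[1/D,1]$.

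Subspaces and linear maps are real unless stated otherwise. Complex versions of our results follow by taking complex spans. Versions for real matrices follow by identifying $\mathbb C^m$ with $\mathbb R^{2m}$. We write $\log$ for $\log_2$.

### Previous results

In $\ell_p$, polynomial dimension always suffices. Any $n$ points embed isometrically in $\ell_p^{n(n-1)/2}$ [1]. Any $k$-dimensional subspace embeds with distortion 2 in $\ell_p^m$ with $m$ polynomial in $k$ [3], and $m=O(k\log k)$ suffices for $p=1$ [16].

For Schatten classes, the best known results are the following.

* Naor, Pisier and Schechtman [13], extending Brinkman and Charikar [4], found $n$-point subsets of $S_1$ that need a subspace of dimension $n^{c/D^2}$ at distortion $D$. They left open whether every $k$-dimensional subspace of $S_1$ embeds with distortion $O(1)$ in $S_1^m$ for some $m=k^{O(1)}$.
* Regev and Vidick [15] found $2n+2$ points of $S_1$ that need $m\ge2^{\lfloor n/2\rfloor-1}$ at distortion $1+1/\mathrm{poly}(n)$. At any constant distortion greater than 1, their points embed in polynomial dimension. They asked whether their lower bound extends to larger distortion, and they asked for *any* upper bound at constant distortion. They also noted that they knew no bounds for $p\notin\{1,2,\infty\}$.

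To my knowledge, no superpolynomial lower bound was known at any constant distortion greater than 1, for any finite $p$.

### New results

Call $\varepsilon:\mathbb N\to\mathbb Q_{>0}$ a *rate* if it is computable, nonincreasing and tends to $0$. The *aspect ratio* of a finite metric space is its diameter divided by its least nonzero distance.

**Theorem 1.** *Let $1\le p<\infty$, $p\ne2$. Let $F:\mathbb N\to\mathbb N$ be computable and let $\varepsilon$ be a rate.*

*(a) For all sufficiently large $k$, some subspace of $S_p$ of dimension at most $k$ has no linear embedding in $S_p^{F(k)}$ with distortion at most $k^{\varepsilon(k)}$.*

*(b) For all sufficiently large $n$, some subset of $S_p$ with at most $n$ points and aspect ratio at most $n$ has no embedding in $S_p^{F(n)}$ with distortion at most $(\log n)^{\varepsilon(n)}$.*

Slowly decreasing rates cover every constant distortion. So the question of [13] has a negative answer, and the upper bound requested in [15] cannot be computable. A finite bound does exist for each distortion greater than 1, by compactness of the Banach–Mazur compactum.

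The range of $p$ is optimal, since computable bounds are elementary for $p=2,\infty$. Since $S_p^m$ contains $\ell_2^m$, the distortion cannot be raised to $\sqrt k$ in (a), by John's theorem, or to $C\log n$ in (b), by Bourgain's theorem [2]. We do not decide whether (a) holds with a fixed positive exponent.

**Corollary 2.** *Let $p\ge1$ be rational, $p\neq 2$, and let $C\ge1$. No algorithm, given a finite metric space with integer distances, approximates its least distortion in $S_p$ within a factor $C$.*

Kirchberg [10] showed that Connes' embedding problem is equivalent to the following assertion: finite-dimensional subspaces of preduals of von Neumann algebras embed in $S_1$ with distortion arbitrarily close to 1. The theorem $\mathrm{MIP}^*=\mathrm{RE}$ [9] therefore refutes this almost isometric assertion. We refute its isomorphic version, with polynomial distortion and for all finite $p\ne2$.

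**Theorem 3.** *There is a tracial von Neumann algebra $\mathcal M$ with separable predual that has the following property. For every $1\le p<\infty$, $p\ne2$, there is $c>0$ such that, for all large $k$, some subspace of $L_p(\mathcal M)$ of dimension at most $k$ needs distortion at least $k^c$ in every linear embedding in $S_p$.*

*Moreover, for no Hilbert space $\mathcal H$ is there a bounded linear map from $B(\mathcal H)$ onto $\mathcal M$.*

### Method

Moore and Russell [12] study a function $\psi:G\to U(m)$ on a finite group through its matrix-valued Fourier coefficients $\widehat\psi(\rho)=\mathbb E_g\,\psi(g)\otimes\rho(g)$. By Plancherel's identity, $\psi$ can resemble a representation only if some coefficient has large operator norm. They prove $\|\widehat\psi(\rho)\|_\infty\le\sqrt{m/d_\rho}$, which gives
$$\sum_{\rho\ne1}d_\rho\|\widehat\psi(\rho)\|_4^4\le\frac m{d_{\min}}\,\mathbb E_g\|\psi(g)\|_4^4 ,$$
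where $d_{\min}$ is the least dimension of a nontrivial irreducible representation. In the other direction, they construct approximate representations as polar parts of minors $\Pi\pi(g)\Pi$ of a true representation $\pi$.

We adopt their Fourier-analytic viewpoint. We consider $T\pi(g)$, where $T$ is an arbitrary linear embedding, and show that an inequality of the displayed type forces $T$ to have large distortion (Section 3). Our Fourier transforms are taken along many overlapping abelian subgroups of one group. This allows a nonlocal game to supply the dimension obstruction in place of $d_{\min}$ (Section 4).

Fourth moments of matrix-valued Fourier coefficients were also studied by Gowers and Hatami [7]. The use of nonlocal games for this problem originates in [15]. Amplifying a gap through a multiplicative relaxation of the game value is in the spirit of Dinur, Steurer and Vidick [5].

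Besides textbook facts, we use three results, each stated where it is needed: the noncommutative little Grothendieck inequality, $\mathrm{MIP}^*=\mathrm{RE}$, and a discretization theorem.

## 2. Tests

A *test* $\mathcal T$ consists of a group $\Gamma$, a group $H=\mathbb F_2^d$, a finite nonempty set $E$, and, for each $e\in E$, a homomorphism $\iota_e:H\to\Gamma$ and a set $\Omega_e\subseteq H$. Its *size* is $|E||H|$.

Put $\Lambda=\bigcup_e\iota_e(H)$. Averages over $e$ and $h$ are uniform, and $\mathbb E_g$ denotes the average over $g=\iota_e(h)$. For an operator-valued function $\psi$ on $\Lambda$, define
$$\widehat\psi_e(a)=\mathbb E_h(-1)^{a\cdot h}\psi(\iota_eh),\qquad a\in H.$$
Fourier inversion and Plancherel's identity read
$$\psi(\iota_eh)=\sum_a(-1)^{a\cdot h}\widehat\psi_e(a),\qquad 
\mathbb E_h\,\psi(\iota_eh)\psi(\iota_eh)^*=\sum_a\widehat\psi_e(a)\widehat\psi_e(a)^*. \tag{1}$$

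Let $\omega_m(\mathcal T)$ be the least $\omega\ge0$ such that every $\psi:\Lambda\to M_m$ satisfies
$$\mathbb E_e\sum_{a\in\Omega_e}\|\widehat\psi_e(a)\|_4^4\le\omega\,\mathbb E_g\|\psi(g)\|_4^4. \tag{2}$$

An *$m$-block algebra* is a finite direct sum $\mathcal A=M_m\oplus\dots\oplus M_m$, with the Schatten norms of block diagonal matrices. Summing over blocks shows that (2) also holds for $\mathcal A$-valued functions.

The product $\mathcal T\times\mathcal T'$ has groups $\Gamma\times\Gamma'$ and $H\times H'$, index set $E\times E'$, homomorphisms $\iota_e\times\iota'_{e'}$, and sets $\Omega_e\times\Omega'_{e'}$. Sizes multiply.

**Lemma 4.** $\omega_m(\mathcal T\times\mathcal T')\le\omega_m(\mathcal T)\,\omega_m(\mathcal T')$.

*Proof.* The Fourier transform on the product is the composition of the transforms in the two variables. For each $e'$ and $a'\in\Omega'_{e'}$, apply (2) for $\mathcal T$ to $g\mapsto\widehat{\psi(g,\cdot)}_{e'}(a')$. Sum over $a'$ and average over $e'$. Then, for each $g$, apply (2) for $\mathcal T'$ to $\psi(g,\cdot)$. ∎

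Let $\mathcal M$ be a von Neumann algebra with a faithful normal tracial state $\tau$, and write $\|x\|_{L_p}=\tau(|x|^p)^{1/p}$. If $\pi$ is a unitary representation of $\Gamma$ in $\mathcal M$, then for each $e$ the operators
$$P_{e,a}=\widehat\pi_e(a),\qquad a\in H,$$
are mutually orthogonal projections with sum 1. We call $\pi$ a *model* of $\mathcal T$ if $P_{e,a}=0$ whenever $a\notin\Omega_e$.

Let $X(\pi)$ be the real span of $\pi(\Lambda)$. It consists of self-adjoint operators and contains every $P_{e,a}$. Its dimension is at most the size of $\mathcal T$. If $\pi$ is a model of $\mathcal T$, then $\pi^{\otimes t}$ is a model of $\mathcal T^t$.

## 3. Embeddings give approximate representations

Put $\gamma_1=1/8$. For $1<p<\infty$, $p\ne2$, put
$$r=\max\Big\{p,\frac p{p-1}\Big\},\qquad\gamma_p=\min\Big\{\frac1r,\ \frac12-\frac1r\Big\}>0.$$

**Theorem 5.** *Let $1\le p<\infty$, $p\neq2$. Let $\pi$ be a model of $\mathcal T$ and let $\mathcal A$ be an $m$-block algebra. Suppose that a linear map $T:X(\pi)\to\mathcal A$ satisfies*
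$$D^{-1}\|x\|_{L_p}\le\|Tx\|_p\le\|x\|_{L_p}\qquad(x\in X(\pi)).$$
*Then $D^{-1}\le5\,\omega_m(\mathcal T)^{\gamma_p}$.*

*Proof.* Write $\omega=\omega_m(\mathcal T)$. Since $\sum_{a\in\Omega_e}\tau(P_{e,a})=1$, for every $e$ we have
$$D^{-p}\le\sum_{a\in\Omega_e}\|TP_{e,a}\|_p^p\le1. \tag{3}$$
By Fourier inversion for $\pi$, every $\psi:\Lambda\to\mathcal A$ and every $e$ satisfy
$$\mathbb E_h\operatorname{Tr}\big(\psi(\iota_eh)^*\,T\pi(\iota_eh)\big)=\sum_{a\in\Omega_e}\operatorname{Tr}\big(\widehat\psi_e(a)^*\,TP_{e,a}\big). \tag{4}$$

**The case $p>1$.** Consider the complex-linear map $\psi\mapsto(\widehat\psi_e(a))_{e\in E,\,a\in\Omega_e}$ on $\mathcal A$-valued functions. Give its domain and target the norms
$$\big(\mathbb E_g\|\psi(g)\|_q^q\big)^{1/q}\quad\text{and}\quad\Big(\mathbb E_e\sum_{a\in\Omega_e}\|Y_{e,a}\|_q^q\Big)^{1/q}.$$
Both are $L_q$-norms of finite-dimensional algebras with weighted traces. The map has norm at most 1 for $q=2$, by (1), and for $q=\infty$, by the triangle inequality. Its norm is at most $\omega^{1/4}$ for $q=4$. The noncommutative Riesz–Thorin theorem [14], applied between 2 and 4 or between 4 and $\infty$, gives
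$$\Big(\mathbb E_e\sum_{a\in\Omega_e}\|\widehat\psi_e(a)\|_r^r\Big)^{1/r}\le\omega^{\gamma_p}\big(\mathbb E_g\|\psi(g)\|_r^r\big)^{1/r}. \tag{5}$$

If $p>2$, take $\psi(g)=T\pi(g)$. Then $\|\psi(g)\|_p\le1$ and $\widehat\psi_e(a)=TP_{e,a}$. So (3) and (5) give $D^{-1}\le\omega^{\gamma_p}$.

If $1<p<2$, choose $\psi(g)\in\mathcal A$ with $\|\psi(g)\|_r=1$ and
$$\operatorname{Tr}(\psi(g)^*T\pi(g))=\|T\pi(g)\|_p\ge D^{-1}.$$
Average (4) over $e$, and apply Hölder's inequality, (3) and (5). Again $D^{-1}\le\omega^{\gamma_p}$.

**The case $p=1$.** Let $\psi(g)\in\mathcal A$ be a unitary polar part of $T\pi(g)$, and put $Y_{e,a}=\widehat\psi_e(a)$. By (4),
$$D^{-1}\le\mathbb E_e\sum_{a\in\Omega_e}\operatorname{Tr}(Y_{e,a}^*\,TP_{e,a}). \tag{6}$$
We will show that the $Y_{e,a}$ have small operator norm outside a corner, and that the corner contributes little to (6).

*Step 1: two densities.* The noncommutative little Grothendieck inequality of Pisier and Haagerup [8] says the following. For every bounded complex-linear map $S$ from a Hilbert space to $(\mathcal A,\|\cdot\|_1)$, there are positive $\alpha,\beta\in\mathcal A$ of trace 1 such that
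$$|\operatorname{Tr}(U^*Sx)|^2\le\|S\|^2\|x\|^2\big(\operatorname{Tr}\alpha UU^*+\operatorname{Tr}\beta U^*U\big)$$
for all $x$ and all $U\in\mathcal A$.

For $x,y\in X(\pi)$, self-adjointness gives
$$\|Tx+iTy\|_1\le\|x\|_{L_2}+\|y\|_{L_2}\le\sqrt2\,\|x+iy\|_{L_2}.$$
So the inequality applies to the complexification of $T$, with $\|S\|\le\sqrt2$. Replace each density by its average with $I/\operatorname{Tr}I$. We obtain *invertible* densities $\alpha,\beta$ such that
$$|\operatorname{Tr}(U^*\,T\pi(g))|\le2\big(\operatorname{Tr}\alpha UU^*+\operatorname{Tr}\beta U^*U\big)^{1/2}\qquad(g\in\Lambda,\ U\in\mathcal A). \tag{7}$$

*Step 2: a common majorant for the coefficients.* Define
$$W_e=\Big(\sum_{a\in\Omega_e}\big(\alpha^{1/4}Y_{e,a}Y_{e,a}^*\alpha^{1/4}\big)^2\Big)^{1/2},\qquad Z_e=\alpha^{-1/4}W_e\,\alpha^{-1/4}.$$
The square root is operator monotone, so $Z_e\ge Y_{e,a}Y_{e,a}^*$ for every $a\in\Omega_e$.

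Apply (2) to the function $\alpha^{1/4}\psi$. Since $\psi(g)$ is unitary, $\|\alpha^{1/4}\psi(g)\|_4^4=1$. Therefore
$$\mathbb E_e\|W_e\|_2^2=\mathbb E_e\sum_{a\in\Omega_e}\|\alpha^{1/4}Y_{e,a}\|_4^4\le\omega.$$
By Cauchy–Schwarz,
$$\mathbb E_e\operatorname{Tr}\alpha Z_e=\mathbb E_e\operatorname{Tr}\alpha^{1/2}W_e\le\omega^{1/2}.$$

*Step 3: truncation.* Fix $\eta>0$, and let $L_e$ be the spectral projection of $Z_e$ for $(\eta^2,\infty)$. Then
$$\|(I-L_e)Y_{e,a}\|_\infty\le\eta\quad(a\in\Omega_e),\qquad\mathbb E_e\operatorname{Tr}\alpha L_e\le\omega^{1/2}\eta^{-2}.$$
The same construction for $\psi^*$ and $\beta$ gives projections $R_e$ with
$$\|Y_{e,a}(I-R_e)\|_\infty\le\eta\quad(a\in\Omega_e),\qquad\mathbb E_e\operatorname{Tr}\beta R_e\le\omega^{1/2}\eta^{-2}.$$
Hence $\|Y_{e,a}-L_eY_{e,a}R_e\|_\infty\le2\eta$. By (3), replacing $Y_{e,a}$ by $L_eY_{e,a}R_e$ changes the right side of (6) by at most $2\eta$.

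For fixed $e$, apply (4) to the function $L_e\psi R_e$. Each of its values $U$ satisfies $UU^*\le L_e$ and $U^*U\le R_e$. So (7) gives
$$\Big|\sum_{a\in\Omega_e}\operatorname{Tr}\big((L_eY_{e,a}R_e)^*\,TP_{e,a}\big)\Big|\le2\big(\operatorname{Tr}\alpha L_e+\operatorname{Tr}\beta R_e\big)^{1/2}.$$
Averaging over $e$ and using concavity of the square root, we conclude that
$$D^{-1}\le2\eta+2\sqrt2\,\omega^{1/4}\eta^{-1}.$$
This holds for all $\eta>0$, so $\omega>0$. Taking $\eta=\omega^{1/8}$ finishes the proof. ∎

## 4. Approximate representations give strategies

A *game* $\mathcal G$ consists of:

* disjoint finite question sets $V_1,V_2$;
* a rational probability distribution on $V_1\times V_2$, with support $E$;
* an answer set $A=\mathbb F_2^\ell$, where $\ell\ge1$;
* a set of winning answers $\Omega_e\subseteq A\times A$ for each $e\in E$.

We discard unused questions, so $V=V_1\cup V_2$ has at most $2|E|$ elements.

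An *$m$-dimensional strategy* consists of a unit vector $\xi\in\mathbb C^m\otimes\mathbb C^m$ and positive matrices $Q^v_b\in M_m$ with $\sum_{b\in A}Q^v_b=I$ for each $v\in V$. On the question pair $e=(v,w)$ it wins with probability
$$\sum_{(b,c)\in\Omega_e}\langle\xi,(Q_b^v\otimes Q_c^w)\xi\rangle.$$
Let $\operatorname{val}_m(\mathcal G)$ be the largest expected winning probability of such a strategy. It is nondecreasing in $m$.

We associate a test $\mathcal T(\mathcal G)$ with the game. Let $\Gamma$ be the free product of copies $j_v(A)$ of $A$, for $v\in V$, modulo the relations that $j_v(A)$ commutes with $j_w(A)$ whenever $(v,w)\in E$. Take $H=A\times A$ and
$$\iota_{(v,w)}(u,u')=j_v(u)j_w(u'),$$
and keep the sets $\Omega_e$.

**Lemma 6.** *Let $s$ be the size of $\mathcal T(\mathcal G)$. If $\operatorname{val}_m(\mathcal G)\le1/2$, then*
$$\omega_m(\mathcal T(\mathcal G))\le1-\frac1{3600s^5}.$$

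*Proof.* Put $\delta=1/(60s^2)$, and suppose that the conclusion fails. Then there is $\psi:\Lambda\to M_m$ with $\mathbb E_g\|\psi(g)\|_4^4=1$ and $\mathbb E_e\Delta_e\le\delta^2/s$, where
$$\Delta_e=\mathbb E_h\|\psi(\iota_eh)\|_4^4-\sum_{a\in\Omega_e}\|Y_{e,a}\|_4^4,\qquad Y_{e,a}=\widehat\psi_e(a).$$
We construct an $m$-dimensional strategy that wins with probability greater than $1/2$.

*Step 1: consequences of near equality.* Put $K(g)=\psi(g)\psi(g)^*$. By (1),
$$K_e:=\mathbb E_hK(\iota_eh)=\sum_aY_{e,a}Y_{e,a}^*,\qquad\text{so}\qquad\|K_e\|_2^2=\sum_{a,a'}\|Y_{e,a}^*Y_{e,a'}\|_2^2.$$
Since $\|\psi(g)\|_4^4=\|K(g)\|_2^2$, it follows that
$$\Delta_e=\mathbb E_h\|K(\iota_eh)-K_e\|_2^2+\sum_{a\ne a'}\|Y_{e,a}^*Y_{e,a'}\|_2^2+\sum_{a\notin\Omega_e}\|Y_{e,a}\|_4^4.$$
Every term is nonnegative. Hence $0\le\Delta_e\le\delta^2/|H|$ for every $e$, and
$$\|K(\iota_eh)-K_e\|_2\le\delta\quad(h\in H),\qquad\|Y_{e,a}^*Y_{e,a'}\|_2\le\delta\quad(a\ne a'). \tag{8}$$

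Let $\sigma=K(1)$. Every subgroup $\iota_e(H)$ contains the identity, so $\|K(g)-\sigma\|_2\le2\delta$ for all $g\in\Lambda$. As $\mathbb E_g\|K(g)\|_2^2=1$, we get $|\,\|\sigma\|_2-1|\le2\delta$, and hence $\|K(g)\|_2\ge1-4\delta$ for all $g\in\Lambda$. Thus, for every $e$,
$$\Big(\sum_{a\in\Omega_e}\|Y_{e,a}\|_4^4\Big)^{1/2}\ge\big((1-4\delta)^2-\delta^2\big)^{1/2}\ge1-5\delta. \tag{9}$$

*Step 2: the strategy.* For $v\in V$ and $b\in A$, put
$$B_b^v=\mathbb E_{u\in A}(-1)^{b\cdot u}\psi(j_vu),\qquad C_b^v=B_b^v(B_b^v)^*,\qquad N_v=\sum_bC_b^v.$$
By Plancherel's identity $N_v=\mathbb E_uK(j_vu)$, so $\|N_v-\sigma\|_2\le2\delta$. Define
$$\rho=\sigma+\sum_{v\in V}|N_v-\sigma|.$$
Then $\rho\ge N_v$ for all $v$, and
$$0<\|\rho\|_2\le1+2\delta+4|E|\delta\le11/10.$$

Let $\widetilde Q_b^v=\rho^{-1/2}C_b^v\rho^{-1/2}$, with inverses taken on the support of $\rho$. These matrices are positive, and $\sum_b\widetilde Q_b^v\le I$. Use them for $v\in V_1$ and use their transposes for $v\in V_2$. In each case, add the missing part of the identity to one arbitrary answer. Take
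$$\xi=\|\rho\|_2^{-1}\sum_{i,j}\rho_{ij}\,e_i\otimes e_j.$$
On questions $(v,w)$, the answers $(b,c)$ then have probability at least
$$\frac{\operatorname{Tr}(\rho\,\widetilde Q_b^v\rho\,\widetilde Q_c^w)}{\|\rho\|_2^2}=\frac{\operatorname{Tr}(C_b^vC_c^w)}{\|\rho\|_2^2}=\frac{\|(B_b^v)^*B_c^w\|_2^2}{\|\rho\|_2^2}. \tag{10}$$

*Step 3: its value.* Fix $e=(v,w)$. By Fourier inversion,
$$B_b^v=\sum_{c'}Y_{e,(b,c')},\qquad B_c^w=\sum_{b'}Y_{e,(b',c)}.$$
So $(B_b^v)^*B_c^w$ equals $Y_{e,(b,c)}^*Y_{e,(b,c)}$ plus fewer than $|H|$ terms $Y_{e,a}^*Y_{e,a'}$ with $a\ne a'$. By (8), (9) and the triangle inequality,
$$\Big(\sum_{(b,c)\in\Omega_e}\|(B_b^v)^*B_c^w\|_2^2\Big)^{1/2}\ge1-5\delta-|H|^{3/2}\delta\ge\frac9{10}.$$
By (10), the strategy wins on every question pair with probability at least $(9/11)^2>1/2$. This is a contradiction. ∎

Lemma 4, Theorem 5 and Lemma 6 combine to give the following.

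**Proposition 7.** *Let $1\le p<\infty$, $p\ne2$. Suppose that $\operatorname{val}_m(\mathcal G)\le1/2$, and that $\mathcal T(\mathcal G)$ has size at most $s$ and has a model $\pi$. For $t\ge1$, give $X(\pi^{\otimes t})$ its $L_p$-norm. This space has dimension at most $s^t$, and every linear embedding of it in an $m$-block algebra with norm $\|\cdot\|_p$ has distortion at least*
$$\frac15\exp\Big(\frac{\gamma_p\,t}{3600s^5}\Big).$$

## 5. Proofs of Theorem 1 and Corollary 2

Fix a standard numbering of Turing machines. "Halts" means halts on the empty input.

**Theorem ($\mathrm{MIP}^*=\mathrm{RE}$; Ji, Natarajan, Vidick, Wright and Yuen [9]).** *There is a computable sequence of games $\mathcal G_i$ with the following properties.*

1. *If machine $i$ does not halt, then $\operatorname{val}_m(\mathcal G_i)\le1/2$ for all $m$.*
2. *If machine $i$ halts, then there are orthogonal projections $Q_b^v$ in some $M_N$, with $\sum_bQ_b^v=I$ for each $v$, such that for every $e=(v,w)\in E$ the projections $Q_b^v$ and $Q_c^w$ commute, and $Q_b^vQ_c^w=0$ whenever $(b,c)\notin\Omega_e$.*

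Property 2 is the existence of a perfect "PCC" strategy in [9, §12], also called a perfect oracularizable synchronous strategy; see [11, §3] for a concise formulation. In that formulation the losing products have zero trace, and they vanish after quotienting by the kernel of the trace. To match our conventions, give the players disjoint copies of the question set and pad the answer sets with losing answers.

In case 2, the formula
$$\pi(j_vu)=\sum_b(-1)^{b\cdot u}Q_b^v$$
defines a representation of $\Gamma$ with $\widehat\pi_{(v,w)}(b,c)=Q_b^vQ_c^w$. It is therefore a model of $\mathcal T(\mathcal G_i)$ in $M_N$ with its normalized trace.

**Lemma 8.** *Let $f:\mathbb N\to\mathbb N$ be computable and nondecreasing. For all sufficiently large $j$ there is $i\le j$ such that machine $i$ halts and $\operatorname{val}_{f(j)}(\mathcal G_i)\le1/2$.*

*Proof.* Given $i$ and $m$, the statement $\operatorname{val}_m(\mathcal G_i)\le1/2$ is decidable, by Tarski's decision procedure for the real field.

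By the parameter theorem and padding, there is a computable function $\theta(z,n)$, strictly increasing in $n$, such that machine $\theta(z,n)$ on the empty input simulates machine $z$ on input $n$. By the recursion theorem, there is a machine $z$ that halts on input $n$ exactly when
$$\operatorname{val}_{f(\theta(z,n+1))}(\mathcal G_{\theta(z,n)})\le1/2. \tag{11}$$

Put $i_n=\theta(z,n)$. If machine $i_n$ did not halt, property 1 would give (11), and so it would halt. Hence it halts, and (11) holds. For $i_n\le j<i_{n+1}$, take $i=i_n$. ∎

### Proof of Theorem 1(a)

We prove the stronger statement in which the target is any $F(k)$-block algebra.

Let $s_j\ge4$ be the largest size of $\mathcal T(\mathcal G_i)$ for $i\le j$, and put
$$c_j=\frac1{7200\,j\,s_j^6}.$$
Since $\varepsilon$ is a rate, we can compute a strictly increasing sequence of integers $k_j$ with $k_j\ge15^{1/c_j}$ and $\varepsilon(k_j)\le c_j$. Put $f(j)=\max_{k\le k_{j+1}}F(k)$.

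Let $k$ be large, and choose $j$ with $k_j\le k<k_{j+1}$. Then $j$ is large, so $1/j\le\gamma_p$ and Lemma 8 applies. It gives a halting machine $i\le j$ with $\operatorname{val}_{F(k)}(\mathcal G_i)\le1/2$. Let $\pi$ be a matrix model of $\mathcal T(\mathcal G_i)$, and put
$$t=\lfloor\ln k/\ln s_j\rfloor\ge(\ln k)/s_j-1\ge1.$$

The space $X(\pi^{\otimes t})$ has dimension at most $k$. Its $L_p$-norm is a multiple of the Schatten norm, so it is isometric to a subspace of $S_p$. By Proposition 7, its distortion in any $F(k)$-block algebra is at least
$$\frac15\exp(2c_js_jt)\ge\frac{k^{2c_j}}{5e}>k^{c_j}\ge k^{\varepsilon(k)}.\qquad∎$$

### Proof of Theorem 1(b)

We use the following theorem of Giladi, Naor and Schechtman [6], with their error parameter set to $1/2$.

**Theorem (discretization).** *There is a universal $\kappa>0$ with the following property. Let $X,Y$ be Banach spaces with $\dim X=d<\infty$, let $D\geq1$, and let $0<\delta\le\kappa/(d^2D)$. Suppose that a maximal $\delta$-separated subset of the unit ball of $X$ embeds in $Y$ with distortion at most $D$. Then there are a probability measure $\nu$ and a linear map $T:X\to L_\infty(\nu;Y)$ such that*
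$$\frac{\|x\|}{2D}\le\|Tx\|_{L_1(\nu;Y)}\le\|Tx\|_{L_\infty(\nu;Y)}\le\frac32\|x\|\qquad(x\in X).$$

Define a computable function and a rate by
$$F'(k)=\max_{n<2^{(k+1)^2}}F(n),\qquad\varepsilon'(k)=3\varepsilon(k)+\frac2{\max\{1,\lfloor\log k\rfloor\}}.$$
For large $n$, put $k=\lfloor\sqrt{\log n}\rfloor$ and $D=(\log n)^{\varepsilon(n)}$. Then
$$F(n)\le F'(k),\qquad D\le k^{3\varepsilon(k)}\le k,\qquad4D\le k^{\varepsilon'(k)}.$$

Let $X\subset S_p$ be the space given by the stronger form of part (a) for $F'$, $\varepsilon'$ and $k$. Let $\mathcal N$ be a maximal $k^{-4}$-separated subset of its unit ball. It has at most $(3k^4)^k\le2^{k^2}\le n$ points, and its aspect ratio is at most $2k^4\le n$.

Suppose that $\mathcal N$ embeds in $S_p^{F(n)}$ with distortion at most $D$. For large $k$ we have $k^{-4}\le\kappa/(k^2D)$. So the discretization theorem embeds $X$ linearly in $L_p(\nu;S_p^{F'(k)})$ with distortion at most $3D$.

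Approximate the images of a basis by simple functions on a common finite partition, closely enough that the distortion is at most $4D$. The functions that are constant on the cells of this partition form a space isometric to an $F'(k)$-block algebra. This contradicts the choice of $X$. ∎

### Proof of Corollary 2

Suppose that such an algorithm exists. We may take $C$ to be an integer. Given $n$, list all metrics on at most $n$ points with distances in $\{1,\dots,n\}$, and keep those on which the algorithm outputs at most $2C$.

Each kept metric has least distortion at most $2C^2$ in $S_p$. It therefore embeds with distortion less than $3C^2$ using finite matrices over $\mathbb Q(i)$. Such an embedding can be found by exhaustive search, since the norms involved are computable. Let $F(n)$ be the largest matrix size found. Then $F$ is computable.

Now take any subset of $S_p$ with at most $n$ points and aspect ratio at most $n$. Scale its least distance to 1 and round all distances up to integers. The result is a metric on the list, within distortion 2 of the original, so it is kept. The subset therefore embeds in $S_p^{F(n)}$ with distortion at most $6C^2$. This contradicts Theorem 1(b) for any rate with $(\log n)^{\varepsilon(n)}\to\infty$. ∎

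## 6. Proof of Theorem 3

We first show that $\mathcal T(\mathcal G_i)$ has a model for some non-halting machine $i$. This adapts the semidecidability argument used in [9] to separate the tensor-product and commuting values of a game.

The group $\Gamma$ of this test has an explicit finite presentation. Fix words in its generators representing the elements $\iota_e(h)$. A model exists if and only if there is a function $\phi$ from the free group on these generators to the closed unit disc such that:

* $\phi(1)=1$, and $\phi$ is positive definite and conjugation invariant;
* $\phi$ equals 1 on every defining relator;
* $\mathbb E_h(-1)^{a\cdot h}\phi(\iota_eh)=0$ for every $e$ and every $a\notin\Omega_e$.

Indeed, a model gives $\phi=\tau\circ\pi$. Conversely, the Gelfand–Naimark–Segal representation of $\phi$ generates a von Neumann algebra with separable predual and a faithful normal tracial state. Faithfulness forces the relators to map to 1 and the forbidden projections to vanish.

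These conditions form a computable list of closed semialgebraic conditions over $\mathbb Q$, each involving finitely many values of $\phi$. By compactness, if they have no common solution, then some finite sublist has none. Tarski's procedure detects this. So the set of $i$ for which there is no model is recursively enumerable. This set is contained in the set of non-halting machines, which is not recursively enumerable. The inclusion is therefore strict.

Fix a non-halting $i$ whose test has a model $\pi$ in an algebra $(\mathcal M_0,\tau)$ with separable predual. Let $s$ be the size of the test. Let $\mathcal M$ be the tracial tensor product of countably many copies of $\mathcal M_0$. For $k\ge s$ and $t=\lfloor\ln k/\ln s\rfloor$, the space $X(\pi^{\otimes t})\subset L_p(\mathcal M)$ has dimension at most $k$.

Suppose that this space embeds linearly in $S_p$ with distortion $D$. Compressing to a large corner embeds it in some $S_p^m$ with distortion at most $2D$. Since $\operatorname{val}_m(\mathcal G_i)\le1/2$ for every $m$, Proposition 7 gives
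$$D\ge\frac1{10}\exp\Big(\frac{\gamma_p\,t}{3600s^5}\Big).$$
For large $k$ this is at least $k^c$, where $c=\gamma_p/(7200s^5\ln s)$.

Finally, suppose that there is a bounded linear surjection $B(\mathcal H)\to\mathcal M$. Its adjoint embeds $L_1(\mathcal M)\subset\mathcal M^*$ isomorphically in $B(\mathcal H)^*=S_1(\mathcal H)^{**}$. By the principle of local reflexivity, all finite-dimensional subspaces of $L_1(\mathcal M)$ then embed in $S_1$ with uniformly bounded distortion. This contradicts the case $p=1$. ∎
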